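\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\Sp{\mathbb{S}}
\def\M{\mathbf{M}}
\def\H{\mathcal{H}}
\def\C{\mathcal{C}}
\def\L{\mathcal{L}}
\def\p{\partial}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The optimal isoperimetric inequality in a ball\\ in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the relative isoperimetric problem in the unit ball in every dimension and codimension. A relative integral cycle whose area is at most that of a spherical cap with free boundary can be filled with at most the volume that this cap cuts off, and equality holds only for the cap. The main step is a sharp lower bound for the area of a free boundary varifold in terms of an upper bound for its mean curvature. Both results hold in all geodesic balls of the three space forms.

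\medskip
\noindent\textbf{Keywords} Isoperimetric problem $\cdot$ free boundary $\cdot$ higher codimension $\cdot$ conformal transformation $\cdot$ Heintze--Karcher inequality

\noindent\textbf{Mathematics Subject Classification} Primary: 49Q20 Secondary: 53C42, 49Q15
\end{abstract}

\section{Introduction}

This paper concerns the isoperimetric problem in the unit ball $\B\subset\R^{n+m}$ for $n$-dimensional surfaces of any codimension $m$. Informally, one takes a surface $\Sigma\subset\B$ whose boundary lies on the sphere $\Sp:=\p\B$ and looks for the smallest $(n+1)$-dimensional surface bounded by $\Sigma$ and a part of $\Sp$. The problem is to bound its volume optimally by the area of $\Sigma$.

For closed surfaces in Euclidean space this problem was solved by Almgren \cite{Alm86}: round spheres are the hardest cycles to fill, in every codimension. His proof rests on a second theorem of independent interest. A closed $n$-dimensional surface with mean curvature $|H|\le n$ has at least the area of the unit $n$-sphere. Santilli \cite{Sa} extended this characterization of spheres to a large class of singular sets. Very recently the sharp Euclidean filling inequality was proved for cycles in CAT(0) spaces \cite{OA,Ly}.

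For surfaces with boundary on a support, much is known when the surface lies \emph{outside} a convex set. There the model is a hemisphere on a hyperplane. This was shown by Choe, Ghomi and Ritor\'e \cite{CGR} in codimension one and by Krummel \cite{Kr} in all codimensions. See \cite{LWW} for minimal submanifolds and \cite{FJMP} for the capillary energy. \emph{Inside} the ball the hypersurface case is classical. By Burago and Maz'ya \cite{BM}, Bokowski and Sperner \cite{BS} and Almgren \cite{Alm87}, the optimal hypersurfaces are spherical caps orthogonal to $\Sp$ and flat disks. Wang and Xia \cite{WX1} proved that there are no other stable ones. Flow proofs for star-shaped hypersurfaces, modelled on the flow of Guan and Li \cite{GL}, were given by Wang and Xia \cite{WX2} and, for a range of contact angles, by Wang and Weng \cite{WW}. All these arguments use that $\Sigma$ encloses a domain. In higher codimension the closest result we know concerns minimal submanifolds. Brendle \cite{Br12} proved that a free boundary minimal submanifold of $\B$ has at least the area of a flat disk. The case of surfaces is due to Fraser and Schoen \cite{FS}, and Freidin and McGrath \cite{FM1,FM2} obtained versions in other balls in several low dimensions.

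We prove the analogues of both theorems of Almgren inside the ball. Let $n,m\ge1$ and $N:=n+m$. To treat all space forms at once, fix $b>-1$ and equip $\overline\B$ with the metric
\begin{equation}\label{metric}
g:=\sigma^{-2}\delta,\qquad \sigma(X):=\frac{(1+b)+(1-b)|X|^2}{2},
\end{equation}
where $\delta$ is the Euclidean metric. It has constant curvature $K:=1-b^2$. The value $b=1$ gives the Euclidean unit ball. Up to scaling, $|b|<1$ gives all geodesic balls in the sphere and $b>1$ all geodesic balls in hyperbolic space. Areas, masses and mean curvatures refer to $g$ unless we say otherwise.

For $\lambda\ge0$ define the \emph{lens} and the \emph{cap}
\begin{align*}
\L_\lambda&:=\big\{X\in\B\cap\R^{n+1}:\ \lambda(1+|X|^2)<2\sqrt{1+\lambda^2}\,X_{n+1}\big\},\\
\C_\lambda&:=\big\{X\in\B\cap\R^{n+1}:\ \lambda(1+|X|^2)=2\sqrt{1+\lambda^2}\,X_{n+1}\big\}.
\end{align*}
Thus $\C_\lambda$ is a piece of an $n$-sphere of Euclidean radius $1/\lambda$ orthogonal to $\Sp$, and $\C_0$ is a flat disk. For every $b$ its mean curvature vector has length $n\lambda$. Let $A(\lambda)$ be the area of $\C_\lambda$ and $V(\lambda)$ the volume of $\L_\lambda$. Both decrease strictly to $0$ as $\lambda\to\infty$.

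A \emph{relative $n$-cycle} is an integer multiplicity rectifiable $n$-current $\Sigma$ of finite mass $\M(\Sigma)$ in the open ball $\B$ with $\p\Sigma=0$ in $\B$. Every compact oriented submanifold with boundary on $\Sp$ is an example. The \emph{filling volume} $\Fill(\Sigma)$ is the least mass of an integer multiplicity rectifiable $(n+1)$-current $\Omega$ with $\p\Omega=\Sigma$ in $\B$. Our main result reads as follows.

\begin{thm}\label{main}
Let $\lambda\geq0$ and let $\Sigma$ be a relative $n$-cycle in $(\B,g)$ with $\M(\Sigma)\le A(\lambda)$. Then
\[
\Fill(\Sigma)\le V(\lambda).
\]
Equality holds if and only if, up to a rotation and the choice of orientation, $\Sigma$ is the cap $\C_\lambda$ with multiplicity one.
\end{thm}

It is deduced from the following area--mean curvature characterization of caps. Its hypothesis is made precise in Definition \ref{def}. It holds for every compact immersed submanifold that meets $\Sp$ orthogonally along its boundary and satisfies $|H|\le n\lambda$.

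\begin{thm}\label{area}
Let $\lambda\ge0$. A nonzero integral $n$-varifold in $(\B,g)$ with free boundary and mean curvature at most $n\lambda$ has mass at least $A(\lambda)$. Equality holds if and only if it is, up to a rotation, the cap $\C_\lambda$ with multiplicity one.
\end{thm}

For $b=1$ and $\lambda=0$ this is Brendle's theorem, but the isoperimetric problem needs all $\lambda>0$. Almgren and Krummel obtain their area bounds by counting the hyperplanes that touch the surface from one side at interior points. This cannot work inside the ball, where there may be no such hyperplanes at all. Instead we map the ball conformally onto a half space and project the half space to the nearest point of the surface. We then integrate the Jacobian of this projection against the weight
\[
\rho(p)=(K+\lambda^2+|p|^2)^{-n-\frac m2}.
\]
The key observation is that the integral over each normal space is bounded by one and the same multiple of the area element of $g$, whatever the position of the tangent plane and the direction of the mean curvature vector. See Propositions \ref{identity} and \ref{bound}. This is why nothing is lost in high codimension.

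The scheme of integrating a Jacobian over normal spaces is that of Heintze and Karcher \cite{HK}, Almgren \cite{Alm86} and Brendle \cite{Br21}. The choice of $\rho$ was suggested by the transport proofs of sharp trace inequalities in \cite{Na,BCFGG}. For singular surfaces we follow the ideas of White \cite{Wh} and Santilli \cite{Sa}, and the use of Ekeland's principle in filling problems is taken from Wenger \cite{We}.

Theorem \ref{main} says in particular that area minimizing submanifolds with free boundary obey the same relative isoperimetric inequality as the totally geodesic ball.

\begin{cor}\label{cor}
Let $\Omega$ be an integer multiplicity rectifiable $(n+1)$-current in $\B$ that has least mass among those with the same boundary in $\B$. If $\M(\Omega)=V(\lambda)$, then its boundary in $\B$ has mass at least $A(\lambda)$. Equality holds only if this boundary is a rotated copy of $\C_\lambda$.
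\end{cor}

Theorem \ref{main} covers the whole range of areas attained by caps, from a point up to the flat disk. We make no claim for cycles of larger mass, or for contact angles other than $\frac\pi2$.

\medskip
\noindent\textit{The paper is arranged in the following way.} Section 2 collects facts on relative cycles and their variations, and proves an integral identity. Section 3 transfers the problem to a half space. Section 4 contains the Jacobian and area estimates and the proofs of the theorems.

\section{Preliminaries}

We refer to \cite{Fe,Si} for currents and varifolds. The boundary operator is always taken in the open ball $\B$, so the part of a boundary that lies on $\Sp$ is ignored.

\subsection{Relative cycles and spherical caps}

We put $\Fill(\Sigma)=\infty$ if $\Sigma$ has no filling. A finite filling volume is attained, by the Federer--Fleming compactness theorem. We first check that the lens is an optimal filling of the cap in every codimension.

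\begin{prop}\label{lens}
$\Fill(\C_\lambda)=V(\lambda)$.
\end{prop}

\begin{proof}
The lens is a filling, so $\Fill(\C_\lambda)\le V(\lambda)$. Consider
\[
P(X):=\Big(X_1,\dots,X_n,\sqrt{X_{n+1}^2+\dots+X_N^2}\Big).
\]
This map is $1$-Lipschitz for $\delta$ and preserves $|X|$. Hence it is a proper map from $\B$ to $\B\cap\R^{n+1}$ that is $1$-Lipschitz for $g$. It fixes $\C_\lambda$ pointwise. If $\p\Omega=\C_\lambda$, then $P_\#\Omega-\L_\lambda$ is a top dimensional cycle in $\B\cap\R^{n+1}$ that vanishes on $\{X_{n+1}<0\}$. By the constancy theorem it is zero. So $\M(\Omega)\ge\M(P_\#\Omega)=V(\lambda)$.
\end{proof}

For relative cycles $\Sigma,\Sigma'$ write $d(\Sigma,\Sigma'):=\Fill(\Sigma-\Sigma')$.

\begin{prop}\label{complete}
Let $\Sigma_0$ be a relative $n$-cycle and let $\mathcal Z$ be the set of relative $n$-cycles $\Sigma$ with $\M(\Sigma)\le\M(\Sigma_0)$ and $d(\Sigma,\Sigma_0)<\infty$. Then $(\mathcal Z,d)$ is a complete metric space on which $\M$ is lower semicontinuous.
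\end{prop}

\begin{proof}
Convergence with respect to $d$ implies weak convergence of currents. Hence $d$ is a metric and $\M$ is lower semicontinuous. A Cauchy sequence has a subsequence $\Sigma_j$ with $\Sigma_{j+1}-\Sigma_j=\p\Omega_j$ and $\sum_j\M(\Omega_j)<\infty$. The series $\sum_{j\ge k}\Omega_j$ converge in mass to integer multiplicity rectifiable currents. Put $\Sigma:=\Sigma_1+\p\sum_{j\geq1}\Omega_j$. This is the weak limit of $\Sigma_j$, so $\M(\Sigma)\le\M(\Sigma_0)$. By the boundary rectifiability theorem $\Sigma$ is a relative cycle, and $d(\Sigma,\Sigma_k)\le\sum_{j\ge k}\M(\Omega_j)\to0$.
\end{proof}

\subsection{The first variation formulas}

Call a smooth vector field $Y$ on $\overline\B$ \emph{admissible} if it is tangent to $\Sp$ along $\Sp$.

\begin{defn}\label{def}
Let an integral $n$-varifold in $\B$ have finite weight measure $\mu$ and approximate tangent planes $T$. It \emph{has free boundary and mean curvature at most $h$} if
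\begin{equation}\label{fv}
\Big|\int\dv^g_TY\,d\mu\Big|\le h\int|Y|_g\,d\mu\qquad\text{for all admissible }Y.
\end{equation}
\end{defn}

Let $\Sigma$ be a relative cycle with weight measure $\mu$, and let $\phi_t$ be the flow of an admissible field $Y$. Each $\phi_t$ is a diffeomorphism of $\overline\B$, so $\Sigma_t:=(\phi_t)_\#\Sigma$ is again a relative cycle. As $t\downarrow0$, the first variation formula and the homotopy formula give
\begin{equation}\label{var}
\M(\Sigma_t)=\M(\Sigma)+t\int\dv^g_TY\,d\mu+o(t),\qquad d(\Sigma_t,\Sigma)\le t\int|Y|_g\,d\mu+o(t).
\end{equation}

\begin{prop}\label{slope}
Let $\Sigma$ be a relative cycle of mass $a>0$. Let $F:[0,a]\to\R$ be increasing with left derivative $F'(a)\in(0,\infty]$, and let $\varepsilon>0$. Suppose that
\begin{equation}\label{slopecond}
F(\M(\Sigma'))\ge F(a)-\varepsilon\, d(\Sigma,\Sigma')
\end{equation}
for all relative cycles $\Sigma'$ with $\M(\Sigma')<a$. Then the varifold of $\Sigma$ has free boundary and mean curvature at most $\varepsilon/F'(a)$.
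\end{prop}

\begin{proof}
Let $Y$ be admissible with $\int\dv^g_TY\,d\mu\ne0$. Replacing $Y$ by $-Y$, we may assume that this number is negative. Then \eqref{slopecond} applies to $\Sigma_t$ for small $t>0$. Dividing by $t$ and using \eqref{var} we get $F'(a)\,|\int\dv^g_TY\,d\mu|\le\varepsilon\int|Y|_g\,d\mu$.
\end{proof}

\subsection{An integral identity}

The next computation is the source of the sharp constant. Put
\[
c_0:=\int_{\{\eta\in\R^m:\,|\eta|<1\}}(1-|\eta|^2)^{n-1}\,d\eta .
\]

\begin{prop}\label{identity}
Let $\gamma\in\R$, $w\in\R^m$, $Q(y):=\gamma+|y|^2$ and $U:=\{y\in\R^m:|y-w|^2<Q(y)\}$. Then
\[
I:=\int_U\big(Q(y)-|y-w|^2\big)^n\,Q(y)^{-n-\frac m2}\,dy\le c_0,
\]
with equality if $\gamma+|w|^2>0$.
\end{prop}

\begin{proof}
If $w=0$ and $\gamma\le0$, then $U$ is empty, so we exclude this case. Put $\beta:=\gamma+|w|^2$ and use the map
\[
\eta(y):=\frac{y-w}{s},\qquad s:=\sqrt{Q(y)},
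\]
from $U$ to the open unit ball of $\R^m$. The integrand equals $(1-|\eta|^2)^nQ^{-m/2}$. The preimages of a point $\eta$ are the points $y=w+s\eta$, where $s$ is a positive root of
\begin{equation}\label{quad}
(1-|\eta|^2)s^2-2(w\cdot\eta)s-\beta=0 .
\end{equation}
Let $\Delta:=(w\cdot\eta)^2+(1-|\eta|^2)\beta$. Since $D\eta=Q^{-1/2}\big(\mathrm{Id}-Q^{-1}(y-w)\otimes y\big)$, we find
\[
\det D\eta=Q^{-\frac m2}\,\frac{\gamma+w\cdot y}{Q}=Q^{-\frac m2}\,\frac{(1-|\eta|^2)s-w\cdot\eta}{s}=\pm Q^{-\frac m2}\,\frac{\sqrt\Delta}{s}.
\]
This vanishes only on a null set. The area formula yields
\[
I=\int_{|\eta|<1}(1-|\eta|^2)^n\sum_s\frac{s}{\sqrt\Delta}\,d\eta,
\]
where the sum runs over the positive roots of \eqref{quad}.

\medskip\noindent\textbf{Case 1}: $\beta>0$. The only positive root is $s=(w\cdot\eta+\sqrt\Delta)/(1-|\eta|^2)$. Therefore
\[
I=\int_{|\eta|<1}(1-|\eta|^2)^{n-1}\Big(1+\frac{w\cdot\eta}{\sqrt\Delta}\Big)d\eta=c_0,
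\]
because the second term is odd in $\eta$.

\medskip\noindent\textbf{Case 2}: $\beta\le0$. Then $w\neq0$. Positive roots exist only if $w\cdot\eta>0$ and $\Delta\ge0$, and their sum is $2w\cdot\eta/(1-|\eta|^2)$. Write $\eta=(\eta_1,\eta')$ with the first axis along $w$. Put $q:=1-\beta/|w|^2\ge1$ and $t:=\sqrt\Delta/|w|$. For fixed $\eta'$ we have
\[
1-|\eta'|^2-t^2=q(1-|\eta|^2),\qquad t\,dt=q\,\eta_1\,d\eta_1 .
\]
It follows that
\[
I=2q^{-n}\int_{\{t>0,\ t^2+|\eta'|^2<1\}}(1-|\eta'|^2-t^2)^{n-1}\,dt\,d\eta'=q^{-n}c_0\le c_0.\qedhere
\]
\end{proof}

\section{A problem in the half space}

In this section, and until the proof of Theorem \ref{area} is complete, we fix $\lambda\geq 0$ and a nonzero integral $n$-varifold with free boundary and mean curvature at most $n\lambda$. Its weight measure is $\mu$.

\subsection{A conformal transformation}

For a point $e\in\Sp$, which we call the pole, define
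\[
x=\Phi(X):=\frac{2(e-X)}{|e-X|^2}+(b-1)e .
\]
Since $x\cdot e=b+(1-|X|^2)/|e-X|^2$, the M\"obius transformation $\Phi$ maps $\overline\B\setminus\{e\}$ onto the closure of the half space
\[
\Pi:=\{x\in\R^N:x\cdot e>b\}.
\]
Write $\hat x:=x+(1-b)e$. The conformal factor of $\Phi$ is $2/|e-X|^2=|\hat x|^2/2$. As $\sigma=1-\frac12(1-b)(1-|X|^2)$, we obtain
\[
\frac{2\sigma}{|e-X|^2}=\frac{|\hat x|^2}{2}-(1-b)(\hat x\cdot e-1)=\frac{1-b^2+|x|^2}{2}.
\]
So in the new coordinates
\begin{equation}\label{tau}
g=\tau^{-2}\delta,\qquad \tau(x):=\frac{K+|x|^2}{2}>0\quad\text{on }\overline\Pi .
\end{equation}

Next we describe the caps. Let $L$ be an $n$-dimensional linear subspace containing $e$ and let $\omega\perp L$ be a unit vector. After a rotation,
\[
\L_\lambda=\big\{X\in\B\cap(L\oplus\R\omega):\ \lambda|e-X|^2<2\,\omega\cdot(e-X)\big\}.
\]
Hence $\Phi(\L_\lambda)=\{\xi+s\omega:\xi\in L\cap\Pi,\ s>\lambda\}$, and $\Phi(\C_\lambda)$ is the half plane $s=\lambda$. Consequently
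\begin{equation}\label{AV}
A(\lambda)=\int_{L\cap\Pi}\Big(\frac{K+\lambda^2+|\xi|^2}{2}\Big)^{-n}d\xi,\qquad
V(\lambda)=\int_\lambda^\infty\!\!\int_{L\cap\Pi}\Big(\frac{K+s^2+|\xi|^2}{2}\Big)^{-n-1}d\xi\,ds .
\end{equation}
Both functions decrease strictly to $0$, and $A'=n\lambda V'$. We may therefore define a continuous, strictly increasing function $F$ on $[0,A(0)]$ by
\begin{equation}\label{F}
F(0)=0,\qquad F(A(\lambda))=V(\lambda).\qquad\text{Then}\quad F'(A(\lambda))=\frac1{n\lambda}.
\end{equation}
For $\lambda=0$ this means that the left derivative is $+\infty$.

We now regard the varifold as lying in $\Pi$. The symbols $\dv_T$, $|\cdot|$, $\H^n$ and the projections $(\cdot)^T$, $(\cdot)^\perp$ onto $T$ and $T^\perp$ are Euclidean. By \eqref{tau} we have $\dv^g_TY=\dv_TY-n\,x\cdot Y/\tau$. So \eqref{fv} gives
\begin{equation}\label{fv2}
\Big|\int\Big(\dv_TY-\frac n\tau\,x\cdot Y\Big)d\mu\Big|\le n\lambda\int\frac{|Y|}{\tau}\,d\mu
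\end{equation}
for every $Y\in C_c^\infty(\R^N,\R^N)$ that is tangent to $\p\Pi$ along $\p\Pi$.

\subsection{Basic facts on the support}

Let $M\subset\overline\Pi$ be the support of $\mu$, viewed as a measure on $\R^N$. It is a nonempty closed set. We write $\Tan(M,x)$ for the cone of all limits of $r_j(a_j-x)$ with $r_j>0$, $a_j\in M$ and $a_j\to x$.

\begin{prop}\label{support}
The set $M$ is countably $(\H^n,n)$-rectifiable, and
\[
\H^n(M\cap\p\Pi)=0,\qquad \int_M\tau^{-n}\,d\H^n\le\mu(\Pi).
\]
For $\H^n$-almost every $x\in M$, the cone $\Tan(M,x)$ is the approximate tangent plane of the varifold.
\end{prop}

\begin{proof}
The Euclidean weight measure is $\mu_0=\tau^n\mu$. Replacing $Y$ by $\tau^nY$ in \eqref{fv2} we get
\[
\Big|\int\dv_TY\,d\mu_0\Big|\le n\int\frac{|x|+\lambda}{\tau}\,|Y|\,d\mu_0
\]
for the same class of fields. Add to the varifold its mirror image in $\p\Pi$. The first variation of the sum along an arbitrary field $Y$ equals that of the original varifold along the sum of $Y$ and its mirror image, and this field is tangent to $\p\Pi$. So the doubled varifold is an integral varifold in $\R^N$ with locally bounded mean curvature.

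By the monotonicity formula \cite[\S17]{Si}, its density is at least $1$ at every point of its support. Moreover, small balls of radius $r$ centred on the support have weight at least $cr^n$, locally uniformly. The first fact shows that the restriction of $\H^n$ to the support is dominated by the weight measure. The weight measure vanishes on $\p\Pi$ by construction, so we obtain all assertions but the last. The second fact shows that $\Tan(M,x)$ agrees with the approximate tangent plane wherever the latter exists in $\Pi$.
\end{proof}

For a symmetric matrix, let $\tr_n$ denote the sum of its $n$ smallest eigenvalues. This is the minimum of its traces over all $n$-planes. The following is a version of the maximum principle in \cite{Wh} that is valid up to the boundary.

\begin{prop}\label{maxp}
Let $f$ be smooth near $x_0\in M$ and let $f|_M$ have a local maximum at $x_0$. If $x_0\in\p\Pi$, assume also that $Df(x_0)\cdot e>0$. Then at $x_0$
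\begin{equation}\label{mp}
\tr_nD^2f\le\frac n\tau\big(x\cdot Df+\lambda|Df|\big).
\end{equation}
\end{prop}

\begin{proof}
Suppose that \eqref{mp} fails. Subtracting $f(x_0)+|x-x_0|^4$, we may assume that $f(x_0)=0$ and that the maximum is strict. Choose a small closed ball $B$ centred at $x_0$ on which \eqref{mp} fails everywhere and such that $f<0$ on $M\cap\p B$. We also require $B\subset\Pi$ if $x_0\in\Pi$, and $Df\cdot e>0$ on $B$ if $x_0\in\p\Pi$.

Take a smooth nondecreasing function $\psi\ge0$ with $\psi(0)>0$ such that $\psi(f)$ vanishes near $M\cap\p B$. Let $Y$ be the field $\psi(f)Df$, multiplied by a nonnegative cut-off function so that it has compact support in $B$ and is unchanged near $M\cap B$. On $M\cap B$ we have $\dv_TY\ge\psi(f)\tr_nD^2f$. Since $x_0$ lies in the support of $\mu$, it follows that
\begin{equation}\label{contr}
\int\Big(\dv_TY-\frac n\tau\,x\cdot Y-\frac{n\lambda}{\tau}|Y|\Big)d\mu>0 .
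\end{equation}
If $x_0\in\Pi$, this contradicts \eqref{fv2}.

If $x_0\in\p\Pi$, then $Y\cdot e\ge0$. Let $\chi$ be smooth and nonincreasing with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. The field
\[
Y_r:=Y-\chi\Big(\frac{x\cdot e-b}{r}\Big)(Y\cdot e)\,e
\]
is tangent to $\p\Pi$ and equals $Y$ on $\{x\cdot e\ge b+r\}$. The term of $\dv_TY_r$ containing $\chi'$ is $-r^{-1}\chi'\,(Y\cdot e)|e^T|^2\ge0$. Hence $\dv_TY_r\ge\dv_TY-C$ and $|Y_r-Y|\le C$, with $C$ independent of $r$. As $\mu(\{b<x\cdot e<b+r\})\to0$, inequality \eqref{contr} holds for $Y_r$ when $r$ is small. This again contradicts \eqref{fv2}.
\end{proof}

\section{Area estimates}

For $p\in\R^N$ choose a point $\pi(p)\in M$ nearest to $p$ in the Euclidean distance. Then $\pi(p)$ is a subgradient at $p$ of the finite convex function
\[
\varphi(p):=\max_{a\in M}\Big(p\cdot a-\frac{|a|^2}{2}\Big).
\]
By the theorems of Alexandrov and Mignot (see \cite{AA}), for almost every $p$ there is a symmetric matrix $S(p)\ge0$ such that, as $u\to0$,
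\begin{equation}\label{alex}
\begin{split}
\varphi(p+u)&=\varphi(p)+\pi(p)\cdot u+\tfrac12S(p)u\cdot u+o(|u|^2),\\
\pi(p+u)&=\pi(p)+S(p)u+o(|u|).
\end{split}
\end{equation}
Let $E$ be the set of all such points in $\Pi$, and put $E_x:=\{p\in E:\pi(p)=x\}$. For $p\in E$, let $J(p)$ be the product of the $n$ largest eigenvalues of $S(p)$. We first estimate this Jacobian from below.

\begin{prop}\label{jacobian}
We have $J>0$ on $E$. Suppose that $x\in M\cap\Pi$ and that $T=\Tan(M,x)$ is an $n$-plane. Then $E_x\subset x+T^\perp$. Moreover, with $Q(y):=K+\lambda^2+|x^T|^2+|y|^2$, there is $w\in T^\perp$ such that
\begin{align}
2\tau(x)+2w\cdot(y-x^\perp)&\le Q(y)-|y-w|^2&&\text{for all }y\in T^\perp,\label{j1}\\
2\tau(x)\,J(x^T+y)^{-\frac1n}&\le 2\tau(x)+2w\cdot(y-x^\perp)&&\text{whenever }x^T+y\in E_x.\label{j2}
\end{align}
\end{prop}

\begin{proof}
\textbf{Step 1}: \emph{test functions.} Let $p\in E$, $x=\pi(p)$, $v=p-x$, $S=S(p)$ and $\varepsilon>0$. For $a\in M$ and small $u$, the definition of $\varphi$ and \eqref{alex} give
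\[
(p+u)\cdot a-\frac{|a|^2}2\le p\cdot x-\frac{|x|^2}{2}+x\cdot u+\frac12(S+\varepsilon)u\cdot u .
\]
For $a$ close to $x$ we may take $u=(S+\varepsilon)^{-1}(a-x)$. This shows that
\[
f_{p,\varepsilon}(a):=v\cdot(a-x)+\frac12\big((S+\varepsilon)^{-1}-\mathrm{Id}\big)(a-x)\cdot(a-x)
\]
has a local maximum on $M$ at $x$. Its gradient there is $v$, and $v\cdot e>0$ if $x\in\p\Pi$. So Proposition \ref{maxp} applies. If $s_1\ge\dots\ge s_N\ge0$ are the eigenvalues of $S$, it bounds $\sum_{i\le n}(s_i+\varepsilon)^{-1}$ independently of $\varepsilon$. Thus $s_n>0$ and $J(p)>0$.

\medskip\noindent\textbf{Step 2}: \emph{a linear bound on each fibre.} Now let $x$ and $T$ be as in the statement, and let $x+v\in E_x$. Since $x$ is a nearest point, $v\cdot u\le0$ for all $u\in\Tan(M,x)=T$. Hence $v\in T^\perp$. Since $\pi$ takes values in $M$, the second line of \eqref{alex} shows that the range of $S(x+v)$ lies in $T$. By Step 1, $S(x+v)$ is therefore positive definite on $T$ and zero on $T^\perp$. Put
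\[
t(v):=\frac1n\tr\big(S(x+v)|_T\big)^{-1},\qquad \ell(v):=\tau(x)\big(t(v)-1\big)-x\cdot v .
\]

Take finitely many points $p_j=x+v_j\in E_x$ and weights $\alpha_j\ge0$ with sum $1$. The function $\sum_j\alpha_jf_{p_j,\varepsilon}$ has a local maximum on $M$ at $x$. Its Hessian preserves $T$ and $T^\perp$. On $T^\perp$ it is $(\varepsilon^{-1}-1)\mathrm{Id}$, and its eigenvalues on $T$ are smaller. So its $\tr_n$ is its trace on $T$. Applying Proposition \ref{maxp} and letting $\varepsilon\to0$, we obtain
\[
\sum_j\alpha_j\,\ell(v_j)\le\lambda\Big|\sum_j\alpha_jv_j\Big| .
\]
This says that in $T^\perp\times\R$ the convex hull of the graph of $\ell$ is disjoint from the open convex cone $\{(v,s):s>\lambda|v|\}$. Separate the two sets by a hyperplane through the origin. It cannot be vertical, because the cone projects onto all of $T^\perp$. We get a vector $\zeta\in T^\perp$ with
\[
|\zeta|\le\lambda,\qquad \ell(v)\le\zeta\cdot v\quad\text{whenever }x+v\in E_x .
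\]
If $E_x$ is empty we take $\zeta=0$.

\medskip\noindent\textbf{Step 3}: \emph{conclusion.} Put $w:=x^\perp+\zeta$ and write $x+v=x^T+y$, so that $v=y-x^\perp$. By the arithmetic-geometric mean inequality,
\[
J(x+v)^{-\frac1n}\le t(v)\le1+\frac{w\cdot v}{\tau(x)},
\]
which is \eqref{j2}. Finally, by \eqref{tau}, for every $y\in T^\perp$
\begin{align*}
2\tau(x)+2w\cdot(y-x^\perp)&=K+|x^T|^2+|x^\perp-w|^2-|w|^2+2w\cdot y\\
&=Q(y)-|y-w|^2-(\lambda^2-|\zeta|^2).
\end{align*}
This gives \eqref{j1}.
\end{proof}

We can now prove the area bound, which is the heart of the paper.

\begin{prop}\label{bound}
We have $\mu(\Pi)\ge A(\lambda)$. If equality holds, then for $\H^n$-almost every $x\in M$
\begin{equation}\label{sign}
e^\perp\cdot(a-x)^\perp\le0\qquad\text{for all }a\in M,
\end{equation}
where $\perp$ denotes the projection onto $\Tan(M,x)^\perp$.
\end{prop}

\begin{proof}
Let $\rho(p):=(K+\lambda^2+|p|^2)^{-n-m/2}$ on $\Pi$. Split $\R^N=L\oplus L^\perp$ with $L$ as in \eqref{AV}. For each $\xi\in L\cap\Pi$, apply Proposition \ref{identity} on $L^\perp$ with $w=0$ and $\gamma=K+\lambda^2+|\xi|^2>0$. This gives
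\begin{equation}\label{total}
\int_\Pi\rho\,dp=c_0\int_{L\cap\Pi}(K+\lambda^2+|\xi|^2)^{-n}d\xi=2^{-n}c_0\,A(\lambda).
\end{equation}

The map $\pi$ is differentiable at each point of $E$. So $E$ is a countable disjoint union of measurable sets on which $\pi$ is Lipschitz \cite[3.1.8]{Fe}, and the $n$-dimensional Jacobian of $\pi$ is $J>0$. The target $M$ is rectifiable by Proposition \ref{support}. The coarea formula \cite[3.2.22]{Fe} therefore yields
\begin{equation}\label{coarea}
\int_\Pi\rho\,dp=\int_M\Big(\int_{E_x}\frac{\rho}{J}\,d\H^m\Big)d\H^n(x).
\end{equation}

By Proposition \ref{support}, Proposition \ref{jacobian} applies at $\H^n$-almost every $x\in M$. At such a point $\rho(x^T+y)=Q(y)^{-n-m/2}$. By \eqref{j1} and \eqref{j2}, the fibre $E_x$ is contained in $x^T+U$, where $U=\{y\in T^\perp:|y-w|^2<Q(y)\}$, and
\begin{equation}\label{fibre}
\int_{E_x}\frac\rho J\,d\H^m\le(2\tau(x))^{-n}\int_U\big(Q(y)-|y-w|^2\big)^nQ(y)^{-n-\frac m2}dy\le 2^{-n}c_0\,\tau(x)^{-n}.
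\end{equation}
The last step is Proposition \ref{identity} with $\gamma=K+\lambda^2+|x^T|^2$. Combining \eqref{total}, \eqref{coarea} and \eqref{fibre} with Proposition \ref{support}, we arrive at
\[
A(\lambda)\le\int_M\tau^{-n}d\H^n\le\mu(\Pi).
\]

Suppose that $\mu(\Pi)=A(\lambda)$. Then \eqref{fibre} is an equality for almost every $x$. The integrand is positive on $U$, so $E_x$ has full measure in $x^T+U$. By \eqref{j1}, the set $x^T+U$ contains $x+\Lambda$, where
\[
\Lambda:=\{v\in T^\perp:w\cdot v\ge0\}
\]
is a closed half space of $T^\perp$, or all of $T^\perp$ if $w=0$. If $x+v\in E_x$, then $x+v$ lies in $\Pi$ and has $x$ as a nearest point. Thus
\[
v\cdot e\ge b-x\cdot e,\qquad 2v\cdot(a-x)\le|a-x|^2\quad\text{for all }a\in M .
\]
By density these inequalities hold for all $v\in\Lambda$. Since $\Lambda$ is a cone, $v\cdot e\ge0$ and $v\cdot(a-x)\le0$ on $\Lambda$. For each $v\in T^\perp$, one of $\pm v$ belongs to $\Lambda$. Hence $(v\cdot e)\,(v\cdot(a-x))\le0$ for all $v\in T^\perp$. Summing over an orthonormal basis of $T^\perp$ gives \eqref{sign}.
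\end{proof}

\begin{rem}
For a smooth submanifold, the vector $w$ can be taken to be $-\tau/n$ times the Euclidean mean curvature vector in $\Pi$, and $n|\zeta|$ is then the length of the mean curvature vector for $g$. Step 2 of Proposition \ref{jacobian} produces a substitute for this vector without any regularity theory.
\end{rem}

The equality case follows by letting the pole vary.

\begin{proof}[\bf Proof of Theorem \ref{area}]
The inequality is Proposition \ref{bound}, and $\C_\lambda$ gives equality. Conversely, assume that the mass is $A(\lambda)$. Let $M_0\subset\B$ be the support of the varifold in the ball. We can choose $X_0\in M_0$, with tangent plane $T_0$, such that \eqref{sign} holds at $x=\Phi(X_0)$ for every pole $e$ in a countable dense subset of $\Sp$.

Consider the inversions
\[
\iota(X):=\frac{X-X_0}{|X-X_0|^2},\qquad \iota_x(a):=\frac{a-x}{|a-x|^2}.
\]
The image $\iota(\Sp)$ is a sphere, with centre $c$ and radius $R$, say. The image $\iota_x(\p\Pi\cup\{\infty\})$ is a sphere with centre $-e/(2(x\cdot e-b))$. The M\"obius transformation $\iota_x\circ\Phi\circ\iota^{-1}$ fixes $\infty$, so it is a similarity. Its linear part is a positive multiple of $D\Phi(X_0)$ and hence maps $T_0$ to $\Tan(M,x)$. It sends $\iota(e)$ to $0$, and it sends $c$ to the centre of the second sphere. Therefore \eqref{sign} becomes
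\begin{equation}\label{sign2}
\big(\iota(X)-\iota(e)\big)^\perp\cdot\big(c-\iota(e)\big)^\perp\ge0\qquad\text{for all }X\in M_0\setminus\{X_0\},
\end{equation}
where $\perp$ now refers to $T_0$. By continuity \eqref{sign2} holds for every $e\in\Sp$.

Fix $X$ and put $u:=(\iota(X)-c)^\perp$. Since $n\ge1$, the vector $(\iota(e)-c)^\perp$ takes every value in $T_0^\perp$ of length at most $R$ as $e$ ranges over $\Sp$. Choose $e$ such that it equals $su$ for some small $s\in(0,1)$. Then \eqref{sign2} reads $-s(1-s)|u|^2\ge0$, so $u=0$. We conclude that $\iota(M_0\setminus\{X_0\})$ lies in the $n$-plane $c+T_0$. This plane passes through the centre of $\iota(\Sp)$ and so is orthogonal to it. Hence $M_0$ lies in an $n$-sphere or $n$-plane orthogonal to $\Sp$. After a rotation, $M_0\subset\C_{\lambda'}$ for some $\lambda'\ge0$.

Let $\vartheta$ be the multiplicity of the varifold, as a function on $\C_{\lambda'}$. Testing \eqref{fv} with fields tangent to $\C_{\lambda'}$ and compactly supported in $\B$ shows that $\vartheta\in W^{1,1}_{\rm loc}$. Being integer valued, $\vartheta$ is constant. Testing with normal fields then gives $\lambda'\le\lambda$. Finally $A(\lambda)=\vartheta A(\lambda')\geq\vartheta A(\lambda)$ forces $\vartheta=1$ and $\lambda'=\lambda$.
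\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $F$ be the function in \eqref{F}. We claim that every relative cycle $\Sigma_0$ with $\M(\Sigma_0)\le A(0)$ satisfies
\begin{equation}\label{goal}
\Fill(\Sigma_0)\le F(\M(\Sigma_0)).
\end{equation}
Since $F$ is increasing, this is the inequality of the theorem.

Fix $\varepsilon\in(0,1)$. By Proposition \ref{complete}, $F\circ\M$ is a nonnegative lower semicontinuous function on the complete metric space $\mathcal Z$. Ekeland's variational principle \cite{Ek} provides $\Sigma\in\mathcal Z$ such that
\begin{align}
F(\M(\Sigma))+\varepsilon\,d(\Sigma,\Sigma_0)&\le F(\M(\Sigma_0)),\label{e1}\\
F(\M(\Sigma'))+\varepsilon\,d(\Sigma,\Sigma')&\ge F(\M(\Sigma))\qquad\text{for all }\Sigma'\in\mathcal Z.\label{e2}
\end{align}
Suppose that $\Sigma\ne0$, and write $\M(\Sigma)=A(\lambda_1)$ with $\lambda_1\geq0$. By \eqref{e2}, \eqref{F} and Proposition \ref{slope}, $\Sigma$ has free boundary and mean curvature at most $n\varepsilon\lambda_1$. There are two cases.

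\medskip\noindent\textbf{Case 1}: $\lambda_1>0$. Theorem \ref{area} gives $\M(\Sigma)\ge A(\varepsilon\lambda_1)>A(\lambda_1)$, a contradiction.

\medskip\noindent\textbf{Case 2}: $\lambda_1=0$. By the equality case of Theorem \ref{area} and the constancy theorem, $\Sigma$ is an oriented flat disk of multiplicity one. Then $d(\Sigma,0)=V(0)$, so $0\in\mathcal Z$. Taking $\Sigma'=0$ in \eqref{e2} gives $\varepsilon V(0)\ge V(0)$, again a contradiction.

\medskip
Hence $\Sigma=0$, and \eqref{e1} says that $\varepsilon\Fill(\Sigma_0)\le F(\M(\Sigma_0))$. Letting $\varepsilon\to1$ proves \eqref{goal}.

It remains to discuss equality. It holds for $\C_\lambda$ by Proposition \ref{lens}. Conversely, let $\M(\Sigma)\le A(\lambda)$ and $\Fill(\Sigma)=V(\lambda)$. Since $F$ is strictly increasing, \eqref{goal} forces $\M(\Sigma)=A(\lambda)$. For every relative cycle $\Sigma'$ of smaller mass, \eqref{goal} and the triangle inequality give
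\[
F(\M(\Sigma'))\ge\Fill(\Sigma')\ge F(\M(\Sigma))-d(\Sigma,\Sigma').
\]
By Proposition \ref{slope} with $\varepsilon=1$, $\Sigma$ has free boundary and mean curvature at most $n\lambda$. Theorem \ref{area} and the constancy theorem now show that $\Sigma$ is a rotated copy of $\C_\lambda$, with multiplicity one and one of its two orientations.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
If $\M(\p\Omega)\le A(\lambda)$, then $\p\Omega$ is a relative cycle by the boundary rectifiability theorem, and $\Fill(\p\Omega)=\M(\Omega)=V(\lambda)$. The equality case of Theorem \ref{main} shows that $\p\Omega$ is a rotated copy of $\C_\lambda$. In particular $\M(\p\Omega)=A(\lambda)$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AA} G. Alberti, L. Ambrosio, A geometrical approach to monotone functions in $\R^n$, Math. Z. 230 (1999), 259--316.

\bibitem{Alm86} F. Almgren, Optimal isoperimetric inequalities, Indiana Univ. Math. J. 35 (1986), 451--547.

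\bibitem{Alm87} F. Almgren, Spherical symmetrization, Rend. Circ. Mat. Palermo (2) Suppl. 15 (1987), 11--25.

\bibitem{BS} J. Bokowski, E. Sperner, Zerlegung konvexer K\"orper durch minimale Trennfl\"achen, J. Reine Angew. Math. 311/312 (1979), 80--100.

\bibitem{BCFGG} F. Bolley, D. Cordero-Erausquin, Y. Fujita, I. Gentil, A. Guillin, New sharp Gagliardo--Nirenberg--Sobolev inequalities and an improved Borell--Brascamp--Lieb inequality, Int. Math. Res. Not. (2020).

\bibitem{Br12} S. Brendle, A sharp bound for the area of minimal surfaces in the unit ball, Geom. Funct. Anal. 22 (2012), 621--626.

\bibitem{Br21} S. Brendle, The isoperimetric inequality for a minimal submanifold in Euclidean space, J. Amer. Math. Soc. 34 (2021), 595--603.

\bibitem{BM} Yu. D. Burago, V. G. Maz'ya, Potential theory and function theory for irregular regions, Consultants Bureau, New York, 1969.

\bibitem{CGR} J. Choe, M. Ghomi, M. Ritor\'e, The relative isoperimetric inequality outside convex domains in $\R^n$, Calc. Var. Partial Differential Equations 29 (2007), 421--429.

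\bibitem{Ek} I. Ekeland, On the variational principle, J. Math. Anal. Appl. 47 (1974), 324--353.

\bibitem{Fe} H. Federer, Geometric measure theory, Springer, New York, 1969.

\bibitem{FS} A. Fraser, R. Schoen, The first Steklov eigenvalue, conformal geometry, and minimal surfaces, Adv. Math. 226 (2011), 4011--4030.

\bibitem{FM1} B. Freidin, P. McGrath, Area bounds for free boundary minimal surfaces in a geodesic ball in the sphere, J. Funct. Anal. 277 (2019).

\bibitem{FM2} B. Freidin, P. McGrath, Sharp area bounds for free boundary minimal surfaces in conformally Euclidean balls, Int. Math. Res. Not. (2020).

\bibitem{FJMP} N. Fusco, V. Julin, M. Morini, A. Pratelli, The isoperimetric inequality for the capillary energy outside convex sets, arXiv:2509.10200.

\bibitem{GL} P. Guan, J. Li, A mean curvature type flow in space forms, Int. Math. Res. Not. (2015), 4716--4740.

\bibitem{HK} E. Heintze, H. Karcher, A general comparison theorem with applications to volume estimates for submanifolds, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 451--470.

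\bibitem{Kr} B. Krummel, Higher codimension relative isoperimetric inequality outside a convex set, arXiv:1710.04821.

\bibitem{LWW} L. Liu, G. Wang, L. Weng, The relative isoperimetric inequality for minimal submanifolds with free boundary in the Euclidean space, arXiv:2002.00914.

\bibitem{Ly} A. Lytchak, Euclidean filling inequalities in CAT(0) spaces, arXiv:2611.13159.

\bibitem{Na} B. Nazaret, Best constant in Sobolev trace inequalities on the half-space, Nonlinear Anal. 65 (2006), 1977--1985.

\bibitem{OA} OpenAI, Sharp integral fillings in CAT(0) spaces, preprint (2026), github.com/openai/math.

\bibitem{Sa} M. Santilli, Normal bundle and Almgren's geometric inequality for singular varieties of bounded mean curvature, arXiv:1903.10379.

\bibitem{Si} L. Simon, Lectures on geometric measure theory, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, Canberra, 1983.

\bibitem{WW} G. Wang, L. Weng, A mean curvature type flow with capillary boundary in a unit ball, arXiv:2001.03118.

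\bibitem{WX1} G. Wang, C. Xia, Uniqueness of stable capillary hypersurfaces in a ball, Math. Ann. 374 (2019), 1845--1882.

\bibitem{WX2} G. Wang, C. Xia, Guan--Li type mean curvature flow for free boundary hypersurfaces in a ball, Comm. Anal. Geom. 30 (2022).

\bibitem{We} S. Wenger, A short proof of Gromov's filling inequality, Proc. Amer. Math. Soc. 136 (2008), 2937--2941.

\bibitem{Wh} B. White, Controlling area blow-up in minimal or bounded mean curvature varieties, J. Differential Geom. 102 (2016), 501--535.

\end{thebibliography}

\end{document}
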